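\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\rad}{\operatorname{rad}}

\begin{document}

\title{Extension of Riemannian foliations with basic mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C12, Secondary 53C40, 58J05}

\keywords{Singular Riemannian foliations, isoparametric submanifolds, analytic continuation, Myers--Nomizu theorem}

\begin{abstract}
We prove that a Riemannian foliation with basic mean curvature, given on an arbitrarily small open subset of a simply connected real analytic Riemannian manifold, extends uniquely to a transnormal system on the whole manifold. This is the analogue for foliations of the extension theorems of Myers and Nomizu. It needs no assumption on the curvature, the codimension or the existence of sections. The main tool is a pointwise bound for the derivatives of a harmonic function in terms of the iterated Laplacians of its square.
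\end{abstract}

\maketitle

\section{Introduction}

Isometries are rigid in two classical senses. By the theorem of Myers and Steenrod, they are automatically smooth. By a theorem of Myers \cite{Myers}, an isometry between connected open subsets of complete, simply connected, real analytic manifolds extends to a global one. Nomizu \cite{Nomizu} proved the corresponding extension theorem for Killing fields.

Singular Riemannian foliations generalize the orbit decompositions of isometric actions, and one would like to know how much of this rigidity survives without a group. Alexandrino and Radeschi \cite{AR} proved a Myers--Steenrod theorem for leaf spaces. Their proof rests on a local property: the mean curvature of the leaves is \emph{basic}, that is, it projects to the local quotients. They derive this property from global hypotheses for foliations of Euclidean spaces \cite[Proposition 4.1]{AR}. It is now known for foliations with closed leaves on all compact normal homogeneous spaces \cite{LMR}, and it underlies the algebraic theory developed in \cite{LR,MR}. Here we prove the converse: this local property alone forces a global foliation to exist.

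A \emph{transnormal system} \cite{Bolton} is a partition of a Riemannian manifold into connected, injectively immersed submanifolds, the \emph{leaves}, such that a geodesic which is normal to one leaf stays normal to the leaves. It is a \emph{singular Riemannian foliation} (SRF) if smooth vector fields tangent to the leaves span all their tangent spaces \cite{Molino}. We call a smooth regular Riemannian foliation with basic mean curvature a \emph{generalized isoparametric foliation} (GIF). A transnormal system on an $n$-manifold is \emph{generalized isoparametric} if its leaves of maximal dimension form a GIF on an open set whose complement has zero $(n-1)$-dimensional Hausdorff measure. For an SRF the condition on the complement always holds.

Extension theorems are classical in space forms when the normal distribution is integrable. M\"unzner \cite{Muenzner} proved that every piece of an isoparametric hypersurface in a sphere lies in a compact one, and Terng \cite{Terng} proved the analogous result in higher codimension. Without integrability, Gromoll and Grove \cite{GG} proved homogeneity results for GIFs of space forms with leaves of dimension at most three. In other ambient spaces, Terng and Thorbergsson \cite{TT}, Heintze, Liu and Olmos \cite{HLO} and T\"oben \cite{Toeben} obtain global foliations from submanifolds that have sections and are already assumed to be compact or complete. To our knowledge, the following result is new for hypersurfaces in general analytic manifolds, and for non-integrable normal distributions it is new even in the round sphere.

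\begin{theorem}\label{main}
Let $M$ be a simply connected real analytic Riemannian manifold, and let $\F$ be a Riemannian foliation with basic mean curvature on a nonempty connected open subset of $M$. Then $\F$ extends to a unique generalized isoparametric transnormal system $\widehat\F$ on $M$. Moreover:
\begin{enumerate}
\item If $M$ is complete, so are the leaves of $\widehat\F$.
\item If the normal distribution of $\F$ is integrable, $\widehat\F$ is an SRF.
\end{enumerate}
\end{theorem}

The theorem applies, for instance, to all simply connected homogeneous spaces and Einstein manifolds, since their metrics are analytic.

\begin{remark}
No hypothesis can be dropped. The parallel curves of a small arc of a non-circular ellipse do not extend to a transnormal system of the plane, and small concentric circles do not extend to one of a flat torus. A smooth metric can be changed at will away from the domain of $\F$. The signature matters too. For the metric $2\,du\,dw+dx^2$ and any function $F$, the function $f=x+F(u)$ satisfies $|\nabla f|^2=1$ and $\Delta f=0$, and its level sets need not have any analytic continuation.
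\end{remark}

\begin{remark}
It is an open problem whether every transnormal system is an SRF \cite[Section 2.1]{MR}. Outside case (2), we do not decide this for $\widehat\F$.
\end{remark}

The main difficulty is to continue $\F$ in the direction of its leaves. We do this with the following inequality, which may be of independent interest.

\begin{theorem}\label{inequality}
Let $K$ be a compact subset of an analytic chart of a real analytic Riemannian manifold. There are constants $\kappa,c>0$ such that, for all $N\ge1$, all $p\in K$ and all functions $f$ harmonic near $p$,
\[
c^N\sum_{|\alpha|=N}\big(\partial^\alpha f(p)\big)^2\ \le\ \Big(\big(\tfrac12\Delta+\kappa^2N^2\big)^N (f^2)\Big)(p).
\]
\end{theorem}

We record two consequences of Theorem \ref{main}. In the first, isoparametric submanifolds are those of \cite{HLO}. In codimension one, they are the hypersurfaces whose nearby parallel hypersurfaces have constant mean curvature.

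\begin{corollary}\label{isoparametric}
In a complete, simply connected, real analytic Riemannian manifold, every connected isoparametric submanifold is an open part of a closed leaf of a polar foliation.
\end{corollary}

\begin{corollary}\label{minimal}
If the leaves of $\F$ in Theorem \ref{main} are minimal, then $\widehat\F$ has no singular leaves. A Riemannian foliation of a connected open subset of the round sphere $S^n$ by minimal leaves of dimension $0<\ell<n$ is the restriction of a Hopf fibration.
\end{corollary}

Section \ref{sketch} outlines the proof of Theorem \ref{main}, and Section \ref{preliminaries} sets up the notation. We prove Theorem \ref{inequality} in Section \ref{proof-inequality}, Theorem \ref{main} in Section \ref{proof-main}, and the corollaries in Section \ref{proof-corollaries}.

\section{Sketch of the proof of Theorem \ref{main}}\label{sketch}

We describe the argument for $M=\RR^n$, in three steps.

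\medskip
\emph{Step 1: Continuing along the leaves.}
Since the mean curvature is basic, the Laplacian preserves basic functions, and $\F$ is locally given by the level sets of harmonic functions. If $f$ is one of them, then
\begin{equation}\label{flat}
(\tfrac12\Delta)^N(f^2)=|\nabla^Nf|^2 .
\end{equation}
M\"unzner \cite{Muenzner} used this identity to show that the Cartan--M\"unzner function is a polynomial. We use that its left hand side is basic. The Taylor series of $f$ therefore converges on balls of one fixed radius at all points of a leaf, and the leaf can be continued indefinitely. On a curved manifold, \eqref{flat} acquires many curvature terms without a sign, and Theorem \ref{inequality} takes its place.

\medskip
\emph{Step 2: Continuing across the leaves.}
We move a leaf along basic normal fields. The foliation continues until the moving leaf collapses onto a focal manifold $P$. The distance to $P$ turns out to be basic, so the foliation restricts to a piece of a small distance tube around $P$. There it is a GIF of smaller codimension, and by induction it extends to the whole tube. Homotheties then extend it to a neighborhood of $P$. The tube is a curved and incomplete manifold, so the induction needs the general form of the theorem even when $M=\RR^n$.

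\medskip
\emph{Step 3: From local to global.}
The extensions in Step 2 have uniform size. An argument of Hopf--Rinow type then shows that the space of germs covers $M$. As $M$ is simply connected, the continuation is single valued. The focal manifolds become the singular leaves.

\section{Preliminaries}\label{preliminaries}

From now on $M$ is a connected real analytic Riemannian manifold of dimension $n$, not necessarily complete. Foliations have leaves of dimension $\ell$ and codimension $k=n-\ell$. Vectors normal to the leaves are called \emph{horizontal}.

\subsection*{Basic functions}
A local function is \emph{basic} if it is constant on plaques. If $\pi$ is a local Riemannian submersion onto $B$ that defines the foliation, and $H$ is the mean curvature field of the leaves, then
\[
\Delta(u\circ\pi)=(\Delta_Bu)\circ\pi-\langle\nabla(u\circ\pi),H\rangle ,
\]
see \cite{AR}. Hence the level sets of a submersion $f=(f_1,\dots,f_k)$ form a GIF if and only if all $\langle\nabla f_a,\nabla f_b\rangle$ and $\Delta f_a$ are basic. In that case $\Delta$ preserves basic functions. We will use two consequences.

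\begin{itemize}
\item[(A1)] Near any point, a GIF is given by the level sets of harmonic functions $f_1,\dots,f_k$ whose gradients are orthonormal at that point. Indeed, the elliptic operator $\Delta_B-\pi_*H$ has local solutions with any prescribed $1$-jet. In particular, every GIF is analytic.
\item[(A2)] On a connected manifold, two analytic foliations that agree on a nonempty open set are equal. An analytic foliation that is a GIF on such a set is a GIF everywhere. An analytic function that is basic on such a set is basic everywhere.
\end{itemize}

\subsection*{The space of germs}
A closed subset of an $n$-manifold is \emph{thin} if its $(n-1)$-dimensional Hausdorff measure is zero. The complement of a thin set in a connected open set is connected and dense. An \emph{almost regular GIF} is a GIF defined outside a thin set. We identify two of them if they agree where both are defined.

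Let $\E^+=\E^+(M)$ be the space of germs of almost regular GIFs of codimension $k$, with the sheaf topology. Let $\E=\E(M)$ be the open dense subset of germs of GIFs. By (A2), $\E^+$ is a Hausdorff manifold. Its projection to $M$ is a local diffeomorphism, along which we pull back the metric. The manifold $\E$ carries a tautological GIF.

For $y\in\E^+$, let $\rad(y)$ be the supremum of all $s$ such that every geodesic of $\E^+$ starting at $y$ exists up to length $s$. Closed balls around $y$ of radius less than $\rad(y)$ are compact, and $\rad(y')\ge\rad(y)-d(y,y')$. If the germ $y$ at $p$ extends to an open set that contains a compact ball $\overline B_s(p)$, then $\rad(y)\ge s$. We write $\rad_0$ for the same function formed in $\E$.

\subsection*{Parallel and focal manifolds}
Let $L$ be the universal cover of a connected open subset of a leaf of $\E$. At one point choose $f=(f_1,\dots,f_k)$ as in (A1), vanishing on the leaf. Transporting $f$ along the leaf gives a germ $f^x$ for every $x\in L$. Each $f^x$ is harmonic, and its gradients are orthonormal at $x$. For $v\in\RR^k$ put
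\[
v(x)=\sum_a v_a\nabla f^x_a,\qquad \Phi(x,v)=\Phi_v(x)=\exp v(x)\in M.
\]
We let $v$ range over an open ball $V$ around $0$ such that $\Phi$ is defined on $L\times V$. Thus $\Phi$ is the normal exponential map of $L$, and it is analytic. Near $L\times\{0\}$ it maps the slices $L\times\{v\}$ into leaves. Let
\[
\phi=\det(d\Phi_v^*\,d\Phi_v),\qquad \psi=\det(d\Phi^*\,d\Phi)
\]
be the squared Jacobians of $\Phi_v$ and $\Phi$.

Along the geodesic $\gamma(t)=\Phi(x,tv)$ we have the \emph{holonomy Jacobi fields} $J_u(t)=d\Phi_{tv}(u)$, for $u\in T_xL$. They are orthogonal to $\dot\gamma$, and $\langle J_u',J_{u'}\rangle=\langle J_u,J'_{u'}\rangle$. Both facts hold at $t=0$ to the required order and persist by the Jacobi equation.

\begin{lemma}\label{parallel}
\begin{enumerate}
\item The functions $\phi$ and $\psi$ do not depend on $x$.
\item The map $\Phi_v$ has constant rank $\ell-m$, where $2m=2m(v)$ is the order of vanishing of $\phi(tv)$ at $t=1$.
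\item Let $\DD=\{v\in V:\psi(tv)\neq0\text{ for }0\le t\le1\}$. The slices form a GIF on $L\times\DD$ for the pulled back metric. Hence $\Phi$ lifts to a local isometry $\widehat\Phi:L\times\DD\to\E$, which extends the given map $L\to\E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $L\times\{0\}$ we have $\frac{d}{dt}\log\phi(x,tv)=-2\langle H,\dot\gamma\rangle$, and the right hand side can be computed in the local quotient. There $\psi$ is the product of $\phi$ with the squared Jacobian of the exponential map of the quotient. So (1) holds near $L\times\{0\}$, and by analyticity everywhere.

Let $u_1,\dots,u_\ell$ be a basis of $T_xL$ whose first $m$ vectors span $\ker d\Phi_v$. The vectors $J'_{u_a}(1)$, $a\le m$, are independent and orthogonal to the image of $d\Phi_v$. Therefore the fields
\begin{equation}\label{frame}
\frac{J_{u_a}(t)}{t-1}\quad(a\le m),\qquad J_{u_a}(t)\quad(a>m)
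\end{equation}
are analytic and independent near $t=1$. It follows that $\phi(tv)$ vanishes to order exactly $2m$, and (2) follows from (1). Statement (3) follows from (A2), since $L\times\DD$ is connected.
\end{proof}

The zeros of $\psi$ are the focal vectors of $L$. We put
\[
\CC=\{v\in V:\psi(tv)\ne0\text{ for }0\le t<1\}.
\]
By the Morse index theorem, $\CC$ is closed in $V$. For $v\in\CC$, the rank theorem shows that $\Phi_v$ maps a small neighborhood of $x$ onto an analytic submanifold of dimension $\ell-m(v)$. We call it a \emph{focal plaque} at $\Phi(x,v)$, also when $m(v)=0$.

\section{Proof of Theorem \ref{inequality}}\label{proof-inequality}

In the chart, write $\Delta=\sum g^{ab}\partial_a\partial_b+\sum h^a\partial_a$. Choose $A\ge1$ and $0<c_0\le1$ such that, on $K$, we have $(g^{ab})\ge c_0I$ and every coefficient $a$ of $\Delta$ satisfies $|\partial^\alpha a|\le A^{|\alpha|+1}|\alpha|!$.

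We identify a bidifferential operator $Q(f,g)=\sum q_{\alpha\beta}\,\partial^\alpha f\,\partial^\beta g$ with its symbol $\sum q_{\alpha\beta}\,\xi^\alpha\eta^\beta$. Products of operators below are always products of symbols. Define
\[
(\mathsf DQ)(f,g)=\tfrac12\big(\Delta(Q(f,g))-Q(\Delta f,g)-Q(f,\Delta g)\big).
\]
Let $\Gamma_m=\mathsf D^m1$, where $1$ is the operator $(f,g)\mapsto fg$. These are the iterated gradients of Bakry and \'Emery \cite{BE}. They are symmetric in $\xi,\eta$, and $\Gamma_1=\sum g^{ab}\xi_a\eta_b$. If $\sigma(\xi)$ is the full symbol of $\Delta$, then
\[
\mathsf DQ=\Gamma_1Q+\sum g^{ab}(\xi_a+\eta_a)\partial_bQ+\tfrac12\Delta Q
-\tfrac12\sum_{\alpha\ne0}\frac1{\alpha!}\Big(\partial_\xi^\alpha Q\,\partial^\alpha\sigma(\xi)+\partial_\eta^\alpha Q\,\partial^\alpha\sigma(\eta)\Big),
\]
where $\partial$ and $\Delta$ act on coefficients. Hence $\Gamma_m$ has degree at most $m$ in $\xi$ and at most $m$ in $\eta$.

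Fix a point of $K$ and a number $R\ge1$, and put $\|Q\|=\sum|q_{\alpha\beta}|R^{|\alpha|+|\beta|}$. We first expand $\Gamma_m$ into connected parts.

\begin{lemma}\label{cumulants}
There are symmetric symbols $W_m$, of degree at most $m$ in each of $\xi$ and $\eta$, such that
\begin{equation}\label{partition}
\Gamma_m=\sum_{\Pi}\prod_{S\in\Pi}W_{|S|},
\end{equation}
where $\Pi$ runs over the partitions of $\{1,\dots,m\}$. If $R\ge3Am$, then
\[
\|W_m\|\le(27n^2A)^m(3Am)^{m-1}R^{m+1}.
\]
\end{lemma}

\begin{proof}
By the definition of $\mathsf D$,
\[
\Gamma_m(f,g)=2^{-m}\sum(-1)^{m_1+m_2}\,\Delta^{m_0}\big(\Delta^{m_1}f\cdot\Delta^{m_2}g\big).
\]
The sum is over all colorings of the \emph{vertices} $1,\dots,m$ with colors $0,1,2$, and $m_s$ is the number of vertices of color $s$. Label the factors of $\Delta^{m_s}$ by the vertices of color $s$, increasing from right to left. Split each factor into its at most $2n^2$ terms, and apply the Leibniz rule.

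The resulting summands are indexed by \emph{diagrams}. In a diagram, each vertex $i$ has a color and a term of $\Delta$, which consists of a coefficient $a_i$ and one or two derivatives, the \emph{legs} of $i$. Each leg has a \emph{target}, namely the factor that it differentiates. The possible targets are as follows.
\begin{itemize}
\item For color $1$: the function $f$, or a smaller vertex of color $1$.
\item For color $2$: the function $g$, or a smaller vertex of color $2$.
\item For color $0$: either function, any vertex of color $1$ or $2$, or a smaller vertex of color $0$.
\end{itemize}
The symbol of a diagram has a factor $\pm\frac12\partial^{\alpha_i}a_i$ for each vertex, where $\alpha_i$ records the legs with target $i$ and the sign depends on the color. It also has a factor $\xi_b$ or $\eta_b$ for each leg $\partial_b$ with target $f$ or $g$.

Join two vertices when one is the target of a leg of the other, and let $W_m$ be the sum of the symbols of all connected diagrams on $m$ vertices. The symbol of a diagram is the product of the symbols of its components. The rules for targets depend only on colors and relative order. This proves \eqref{partition}. The symmetry and the degree bounds of $W_m$ follow from \eqref{partition} by induction on $m$.

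To estimate $W_m$, first choose the colors and the terms. Then decide for each leg whether its target is $f$, $g$ or a vertex. There are at most $(3\cdot2n^2\cdot9)^m$ such choices. Suppose that $d$ legs go to vertices. Then $d\le2m$, and in a connected diagram $d\ge m-1$. If $d_i$ of these legs go to $i$, the sum of $\prod d_i!$ over all ways of sending $d$ legs to $m$ vertices is
\[
m(m+1)\cdots(m+d-1)\le(3m)^d.
\]
So each of our choices contributes to $\|W_m\|$ at most
\[
2^{-m}A^{m}(3Am)^dR^{2m-d}\le2^{-m}A^m(3Am)^{m-1}R^{m+1}.\qedhere
\]
\end{proof}

For symmetric symbols, write $Q\succeq0$ if the matrix $(q_{\alpha\beta})$ is positive semidefinite. Equivalently, $Q$ is a sum of terms $s(\xi)s(\eta)$ with real polynomials $s$. Products of such symbols are again $\succeq0$, so inequalities may be multiplied by symbols $\succeq0$. Put $w=R^2+\Gamma_1$. Then
\begin{equation}\label{w}
w^m\succeq c_0^m\Big(R^2+\sum_a\xi_a\eta_a\Big)^m\succeq c_0^m\sum_{|\alpha|\le m}R^{2m-2|\alpha|}\xi^\alpha\eta^\alpha .
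\end{equation}
The operator norm of a matrix is at most the sum of the absolute values of its entries. Since $W_m$ has degree at most $m$ in each variable, \eqref{w} gives $\pm W_m\preceq c_0^{-m}R^{-2m}\|W_m\|\,w^m$.

Now let $C=3A(27n^2A/c_0)^2$, $\kappa=6eC$ and $R=\kappa N$. By Lemma \ref{cumulants},
\begin{equation}\label{small}
\pm W_m\preceq(Cm/R)^{m-1}w^m\qquad(2\le m\le N).
\end{equation}
Put $G_j=(R^2+\mathsf D)^j1$. By the binomial theorem, $G_j$ is given by the right hand side of \eqref{partition}, with $m=j$ and with $W_1=\Gamma_1$ replaced by $w$. Singling out the block that contains $j+1$, we get
\begin{equation}\label{recursion}
G_{j+1}=wG_j+\sum_{m=2}^{j+1}\binom j{m-1}W_mG_{j+1-m}.
\end{equation}

We claim that $G_{j+1}\succeq\frac12wG_j$ for $0\le j<N$. The proof is Dobrushin's induction for polymer partition functions \cite{Dobrushin}, carried out in the order $\succeq$. Assume the claim for all smaller indices. Then $G_0,\dots,G_j\succeq0$ and $w^{m-1}G_{j+1-m}\preceq2^{m-1}G_j$. Together with \eqref{small}, this gives
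\[
W_mG_{j+1-m}\succeq-(2Cm/R)^{m-1}\,wG_j .
\]
We have $\binom j{m-1}m^{m-1}\le N^{m-1}m^m/m!\le(eN)^{m-1}$, and $2eCN/R=1/3$. So \eqref{recursion} yields
\[
G_{j+1}\succeq\Big(1-\sum_{m\ge2}3^{1-m}\Big)wG_j=\tfrac12wG_j,
\]
as claimed.

It follows that $G_N\succeq2^{-N}w^N\succeq(c_0/2)^N\sum_{|\alpha|=N}\xi^\alpha\eta^\alpha$. If $f$ is harmonic, then $(\mathsf DQ)(f,f)=\frac12\Delta(Q(f,f))$ for every $Q$, so $G_N(f,f)=(\frac12\Delta+R^2)^N(f^2)$. Theorem \ref{inequality} follows with $c=c_0/2$. \qed

\section{Proof of Theorem \ref{main}}\label{proof-main}

We follow the steps of Section \ref{sketch}, with $L$, $f^x$ and $\Phi$ as in Section \ref{preliminaries}.

\begin{proposition}\label{normal-family}
Every $p\in M$ has a neighborhood $O$ with the following property. For every $x\in L$ lying over $O$, the germ $f^x$ extends to a submersion on $O$ that defines a GIF. Every sequence of these submersions has a subsequence that converges, with all derivatives, to a submersion that defines a GIF.
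\end{proposition}

\begin{proof}
Apply Theorem \ref{inequality} to a compact neighborhood of $p$ in a chart. The function $(\frac12\Delta+\kappa^2N^2)^N(f^x_a)^2$ is basic. Its value at $x$ is therefore the same for all $x\in L$, and we may estimate it at one fixed point $x_0$. By analyticity, $|\Delta^j(f_a^{x_0})^2|\le C_1^{j+1}(2j)!$ at $x_0$ for some $C_1$ and all $j$. As $(2j)!\le(2N)^{2j}$ for $j\le N$, the value in question is at most $C_1(2C_1+\kappa^2)^NN^{2N}$.

Theorem \ref{inequality} now gives $|\partial^\alpha f_a^x(x)|\le C_2^{|\alpha|+1}\alpha!$ for all $\alpha$ and all $x$ over the chosen neighborhood, with $C_2$ independent of $x$. Hence, for $x$ over a smaller neighborhood, the germs $f^x$ extend to uniformly bounded holomorphic maps on a fixed complex neighborhood of $p$. Their gradients are orthonormal at $x$. So on a small ball $O$ around $p$ their Gram matrices are at least $\frac12I$. The proposition follows from (A2) and Montel's theorem.
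\end{proof}

The next lemma will let us restrict the foliation to tubes.

\begin{lemma}\label{tube}
Let $v\in\CC$ and $\gamma(t)=\Phi(x,tv)$, and let $P$ be a focal plaque at $\gamma(1)$. Then $d(\cdot,P)^2$ is basic for the germ $\widehat\Phi(x,tv)$, for all $t<1$ close to $1$.
\end{lemma}

\begin{proof}
This is clear for $v=0$, so let $v\neq0$. Near $\dot\gamma(0)$, the horizontal vectors form an analytic submanifold of $TM$ tangent to the geodesic flow. Let $S$ be its image under the time one map of this flow. For $t<1$ close to $1$, the germ of $S$ at $\dot\gamma(t)$ is the germ of the horizontal bundle of $\widehat\Phi(x,tv)$.

Since $\Phi_v$ has constant rank, the basis in \eqref{frame} can be chosen to depend analytically on the point $x'\in L$ near $x$. Let $T(x',t)$ be the span of the fields \eqref{frame}. For $t<1$ it is the tangent space of the leaf of $\widehat\Phi(x',tv)$, while $T(x',1)$ contains the tangent space of $P$. Consider the analytic manifold
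\[
E=\{(x',t,\zeta):\zeta\in T_{\Phi(x',tv)}M,\ \zeta\perp T(x',t)\},
\]
restricted to a small connected neighborhood of $(x,1,\dot\gamma(1))$. The map $E\to TM$, $(x',t,\zeta)\mapsto\zeta$, sends a nonempty open subset of $\{t<1\}$ into $S$. By analyticity it sends all of $E$ into $S$.

At $t=1$ this map takes values in the normal bundle $\nu P$. We claim that it is a submersion to $\nu P$ at $(x,1,\dot\gamma(1))$. Moving the geodesic $\gamma$ in a direction $u\in T_xL$ produces the tangent vector $(J_u(1),J_u'(1))$. These vectors project onto $T_{\gamma(1)}P$. For $u\in\ker d\Phi_v$, they are tangent to the fiber of $\nu P$ and span the orthogonal complement of $T_{\gamma(1)}P$ in $T(x,1)$. Varying $\zeta$ supplies $T(x,1)^\perp$, and the claim follows.

Thus $S$ contains a neighborhood of $\dot\gamma(1)$ in $\nu P$. For $t<1$ close to $1$, the corresponding normal geodesics of $P$ fill a neighborhood of $\gamma(t)$, and they are horizontal there. Their velocities are proportional to the gradient of $d(\cdot,P)^2$, so this function is basic.
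\end{proof}

\begin{proposition}\label{covering}
For every connected real analytic Riemannian manifold $M$, each component of $\E^+(M)$ is a covering space of $M$.
\end{proposition}

\begin{proof}
We use induction on the codimension $k$, for all $M$ at once. For $k=0$ we have $\E^+=M$. Let $k\ge1$ and $q\in M$. Choose $r>0$, less than the injectivity radius at $q$, such that $\overline B_{10r}(q)$ is compact. We will show that
\begin{equation}\label{goal}
\rad(y)\ge r\quad\text{for all }y\in\E\text{ over }B_r(q).
\end{equation}
By density, the same then holds for $y\in\E^+$. So every germ over $B_r(q)$ continues to $q$ along a radial geodesic, and every germ over $q$ extends to $B_r(q)$. This means that $B_r(q)$ is evenly covered.

Fix $y$ as in \eqref{goal}. Let $L_y$ be the leaf through $y$ in $\E(B_{6r}(q))$, let $L$ be its universal cover, and let $V$ be the ball of radius $4r$. Let $L'\subset L$ be the set of points over $\overline B_{4r}(q)$.

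\begin{lemma}\label{uniform}
For each $v\in\CC$ there is $\delta>0$ such that, for all $x\in L'$, the limit $\widehat\Phi(x,v)=\lim_{t\nearrow1}\widehat\Phi(x,tv)$ exists in $\E^+$ and $\rad\widehat\Phi(x,v)\ge\delta$. If $m(v)=0$, the limit lies in $\E$ and $\rad_0\widehat\Phi(x,v)\ge\delta$.
\end{lemma}

\begin{proof}
It suffices to find, in every sequence $x_i\in L'$, a subsequence for which some $\delta$ works. By Proposition \ref{normal-family} we may assume that the base points of the $x_i$ converge in $M$, and that the $f^{x_i}$ converge on a fixed neighborhood of the limit. The plaques $\{f^{x_i}=0\}$ through the $x_i$ then converge smoothly to a plaque of a GIF, and they lift to $L$.

Parametrize these plaques by a fixed disc $D$, with its center going to $x_i$. The resulting maps $\Phi^i:D\times V\to M$ converge smoothly to the map $\Phi^\infty$ of the limit plaque. The limit has the same function $\phi$. By Lemma \ref{parallel}, $\Phi^\infty_v$ therefore has rank $\ell-m$, where $m=m(v)$.

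Choose a small disc $D'\subset D$ of dimension $\ell-m$ through the center, whose closure is embedded by $\Phi^\infty_v$. The focal plaques $P_i=\Phi^i_v(D')$ converge smoothly. Hence there are $\epsilon,\delta>0$ such that, for large $i$, the normal exponential map of $P_i$ is a diffeomorphism from the vectors of length less than $2\epsilon$ onto an open set $O_i$ containing the compact ball $\overline B_\delta(\Phi(x_i,v))$.

\emph{The case $m=0$.} After decreasing $\epsilon$ and $\delta$, the discs $\Phi^i_{tv}(D')$ have such tubes as well, for all $t$ close to $1$. For $t<1$ they are plaques of $\E$. By Lemma \ref{parallel}(3), applied to these plaques, the germs along them extend to GIFs on their tubes. So $\rad_0\widehat\Phi(x_i,tv)\ge\delta$ for all $t<1$ close to $1$, and the assertion follows.

\emph{The case $m>0$.} Here $v\ne0$, and we may assume $\epsilon<|v|$. Let $\rho$ be the normal distance to $P_i$ on $O_i$, and put $\Sigma=\{\rho=\epsilon\}\cong P_i\times S^{k+m-1}$. The geodesic $\gamma(t)=\Phi(x_i,tv)$ crosses $\Sigma$ at a time $t_1<1$ and then runs radially to $P_i$. By Lemma \ref{tube} and (A2), $\rho$ is basic for the germ $\widehat\Phi(x_i,t_1v)$. This germ therefore restricts to a germ of a Riemannian foliation of codimension $k-1$ on $\Sigma$. Its mean curvature is the part of $H$ orthogonal to $\nabla\rho$, and so it is basic.

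We extend the restricted germ to an almost regular GIF on $\Sigma$, with thin singular set $Z_\Sigma$. If $k=1$, it has the single leaf $\Sigma$. If $k\ge2$, then $\Sigma$ is simply connected, and the extension exists by the induction hypothesis.

The flow of $\nabla\rho$ identifies $O_i\setminus P_i$ with $\Sigma\times(0,2\epsilon)$. Transport the foliation of $\Sigma\setminus Z_\Sigma$ to all levels of $\rho$. Since $\nabla\rho$ is a basic vector field near $\gamma(t_1)$, the resulting analytic foliation agrees there with $\widehat\Phi(x_i,t_1v)$. By (A2) it is a GIF. It is defined on the complement in $O_i$ of
\begin{equation}\label{cone}
P_i\cup\big(Z_\Sigma\times(0,2\epsilon)\big).
\end{equation}
This set is thin, because $P_i$ has codimension $k+m\ge2$. We have obtained a section of $\E^+$ over $O_i$. By uniqueness of lifts it passes through $\widehat\Phi(x_i,tv)$ for $t_1\le t<1$, and the assertion follows.
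\end{proof}

Let $X=\{\widehat\Phi(x,v):x\in L',\ v\in\CC,\ |v|\le2r\}$. We claim that $\rad$ has a positive lower bound on $X$. Otherwise there are $x_i\in L'$ and $v_i\to v$ in $\CC$ with $\rad\widehat\Phi(x_i,v_i)\to0$. For fixed $t<1$ and large $i$, the segment from $tv_i$ to $tv$ lies in the open set $\DD$. Consequently
\[
d\big(\widehat\Phi(x_i,v_i),\widehat\Phi(x_i,v)\big)\le(1-t)(|v_i|+|v|)+C_3|v_i-v|,
\]
where $C_3$ depends only on $r$ and the curvature of $\overline B_{10r}(q)$. The left hand side therefore tends to zero, which contradicts Lemma \ref{uniform}. So we can fix $\delta>0$ with $\rad\ge\delta$ on the closure $\overline X$.

On the component of $y$ in $\E^+$, put $u=d(\cdot,L_y)$ and
\[
\Omega=\{z:d(z,y)+u(z)<2r\}.
\]
Any curve from $z\in\Omega$ to $L_y$ of length close enough to $u(z)$ stays in $\Omega$. We show that $\Omega\subset\overline X$. Suppose that $\Omega\cap\{u\le s\}\subset\overline X$. This holds for $s=0$. Let $z\in\Omega$ with $u(z)\le s+\delta/3$.

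Take a minimizing sequence of curves from $z$ to $L_y$. Eventually every point of these curves is within $\delta/2$ of $\Omega\cap\{u\le s\}$, so $\rad\ge\delta/2$ along them. By the Arzel\`a--Ascoli theorem they subconverge to a shortest geodesic between $z$ and a point $\bar x\in\overline{L_y}$, which lies over $B_{3r}(q)$. By Lemma \ref{uniform} with $v=0$, we have $\bar x\in\E$. A plaque through $\bar x$ is a limit of plaques of $L_y$, so it lies in $\overline{L_y}$. Hence the geodesic is horizontal at $\bar x$, and this plaque has no focal point in its interior.

Choose $x_i\in L'$ whose images converge to $\bar x$ and whose normal frames $\nabla f_a^{x_i}$ converge. The initial velocity of the geodesic is $\lim v(x_i)$ for some $v$ with $|v|<2r$. In the limit frame, the plaque through $\bar x$ has the same function $\psi$ as $L$. Thus $v\in\CC$, and $z=\lim\widehat\Phi(x_i,v)\in\overline X$.

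By induction on $s$, in steps of $\delta/3$, we conclude that $\rad\ge\delta$ on $\Omega$. A geodesic from $y$ stays in $\Omega$ as long as its length is less than $r$, so it can be continued up to length $r$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $M$ is simply connected, the component of $\E^+$ that contains the germs of $\F$ maps isometrically onto $M$. We obtain a GIF that extends $\F$, defined on a maximal open set $M_0$ with thin complement. It remains to construct the singular leaves and to verify the stated properties.

\emph{The leaves.} Let $q\in M$, and apply the proof of Proposition \ref{covering} to a point $y\in M_0$ close to $q$. Every $z$ near $q$ is joined to $\overline{L_y}$ by a shortest geodesic. This geodesic starts in the compact set $\overline{L_y}\cap\overline B_{3r}(q)\subset M_0$, is horizontal there, and has no interior focal point. In particular, there is a focal plaque $P$ at $q$. The function $h=d(\cdot,P)^2$ is analytic on a ball $O$ around $q$. By Lemma \ref{tube} and (A2), it is basic on $O\cap M_0$.

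Let $P'$ be another focal plaque at $q$, obtained from any leaf in $M_0$ by a map $\Phi'_{v'}$. For $t<1$ close to $1$, the function $h\circ\Phi'_{tv'}$ is locally constant. Letting $t\to1$, we see that $h$ vanishes on $P'$ near $q$. So $P'\subset P$ near $q$, and by symmetry the two germs are equal. We denote this germ by $P_q$.

If $q'\in P_q$ is close to $q$, then $P_{q'}$ is the germ of $P_q$ at $q'$. The germs $P_q$ therefore fit together to a partition $\widehat\F$ of $M$ into connected, injectively immersed submanifolds. For $q\in M_0$, the germ $P_q$ is the plaque through $q$. For $q\notin M_0$, Lemma \ref{uniform} shows that $\dim P_q<\ell$.

\emph{Transnormality.} Let $\HH\subset TM$ be the closure of the horizontal bundle of $M_0$. We claim that
\begin{equation}\label{closure}
\HH\cap T_qM=\nu_qP_q\qquad\text{for all }q\in M.
\end{equation}
By continuity, $\nabla h\in\HH$ on all of $O$. As $\HH$ is closed and invariant under scaling, it contains $\nu_qP_q$.

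Conversely, let $\zeta_i\to\zeta\in T_qM$, with $\zeta_i$ horizontal at $z_i\in M_0$. Shortest geodesics from $\overline{L_y}$ to the $z_i$ subconverge to a shortest geodesic from $\overline{L_y}$ to $q$. Their initial points converge in $M_0$, so their holonomy Jacobi fields converge too. The values of these fields at the endpoints span $T_{z_i}P_{z_i}$ and $T_qP_q$, respectively. Hence $\zeta\perp T_qP_q$, which proves \eqref{closure}.

For a geodesic $\gamma$, the set of $t$ with $\dot\gamma(t)\in\HH$ is closed. It is also open, since a geodesic normal to $P_q$ at $q$ is tangent to $\nabla h$ nearby. By \eqref{closure}, $\widehat\F$ is a transnormal system. It also follows that $h$ is locally constant along every leaf in $O$.

\emph{Uniqueness.} Let $\F'$ be another generalized isoparametric extension, with regular set $M_0'$. By (A2) and the maximality of $M_0$, we have $M'_0\subset M_0$, and the foliations agree on $M_0'$. Let $P'$ be the leaf of $\F'$ through $q$. The normal vectors of $P'$ whose geodesics meet $M_0'$ are dense in $\nu P'$, and they lie in $\HH$. So $\nu_qP'\subset\nu_qP_q$. Comparing dimensions gives $M_0'=M_0$.

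The vectors of $\nu_qP_q$ whose geodesics meet $M_0$ form a nonempty open subset. They are normal to $P'$, because $\F'$ is transnormal. Thus $\F'$ and $\widehat\F$ have the same tangent spaces everywhere. Then $h$ vanishes on a neighborhood of $q$ in $P'$, so this neighborhood is open in $P_q$. As the leaves are connected, $\F'=\widehat\F$.

\emph{Completeness.} If $M$ is complete, a path of finite length in a leaf converges to a point $q\in M$. The function $h$ is constant on the tail of the path, and hence zero. So the tail lies in $P_q$, and the path converges in the leaf. This proves (1).

\emph{The integrable case.} By analyticity, the horizontal distribution is integrable on $M_0$, and its integral manifolds are totally geodesic. Let $q\notin M_0$ and $P=P_q$. Lift a smooth vector field $Y$ on $P$ to $\nu P$ by the normal connection, and push the lift forward to a smooth field $\widehat Y$ near $q$. Along a normal geodesic $\gamma$ of $P$, the field $\widehat Y$ is a Jacobi field $J$, with $J(0)$ and $J'(0)$ tangent to $P$.

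By \eqref{cone}, for a dense set of these geodesics we have $\gamma(t)\in M_0$ for all $t>0$ in a fixed tube. Along such a geodesic, the horizontal spaces are parallel and invariant under the Jacobi operator. Their limit at $t=0$ lies in $\nu P$, by \eqref{closure}. So $J$ is orthogonal to them. By continuity, $\widehat Y$ is orthogonal to $\HH$, that is, tangent to all leaves. After multiplication by a cutoff function, such fields span $T_qP$. This proves (2).
\end{proof}

\section{Proof of Corollaries \ref{isoparametric} and \ref{minimal}}\label{proof-corollaries}

\begin{proof}[Proof of Corollary \ref{isoparametric}]
By \cite[Proposition 2.3 and Theorem 2.4]{HLO}, the local parallel manifolds of an isoparametric submanifold form a GIF with integrable normal distribution. Its germs along the connected submanifold lie in a single leaf of $\E$. By Theorem \ref{main}, the submanifold is an open part of a regular leaf of an SRF whose normal distribution is integrable on the regular part. On a complete manifold such an SRF is polar \cite{Alexandrino}. A polar foliation of a complete simply connected manifold has closed leaves \cite{Lytchak}.
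\end{proof}

\begin{proof}[Proof of Corollary \ref{minimal}]
By analyticity $H=0$ on $M_0$, so $\phi\equiv1$ for every leaf. By Lemma \ref{parallel}, all focal plaques have dimension $\ell$. Hence $M_0=M$.

Now let $M=S^n$. By the work of Gromoll, Grove, Wilking and Lytchak, see \cite[Corollary 1.2]{LW}, a regular Riemannian foliation of $S^n$ with $0<\ell<n$ is either the Hopf fibration of $S^{15}$ by $7$-spheres, or it consists of the orbits of an isometric action of $\RR$ or $SU(2)$ with discrete isotropy groups. In the last two cases, let $Y_1,\dots,Y_\ell$ be the Killing fields of a basis of the Lie algebra. Then $H=-\nabla\log|Y_1\wedge\dots\wedge Y_\ell|$, so this norm is constant.

For $\RR$, this says that $Y_1$ is a multiple of an orthogonal complex structure, and we obtain the complex Hopf fibration. For $SU(2)$, no weight is zero, so every irreducible summand is a complex representation of some spin $s\in\frac12+\mathbb Z$. In the standard basis, at a unit vector of weight $\mu$ in such a summand,
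\[
|Y_1\wedge Y_2\wedge Y_3|=\tfrac12|\mu|\big(s(s+1)-\mu^2\big).
\]
The values for $\mu=s$ and $\mu=\frac12$ agree only if $(s-\frac12)^2=0$. So all summands have spin $\frac12$, and we obtain the quaternionic Hopf fibration.
\end{proof}

\end{document}
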